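\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\title{The Stein--Str\"omberg Problem on the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the centered Hardy--Littlewood maximal operator over the
geodesic balls of the standard torus $\T^n$ has no dimension-free weak type
$(1,1)$ bound. The best constant is at least $c_\eps n^{1/6-\eps}$. The same
holds on the $\ell^q$ powers of any compact homogeneous metric space $(X,d)$
for which $d^q$ is not of negative type. As a consequence, Lebesgue's
differentiation theorem fails in $L^1$ for the balls of many Hilbertian
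metrics on the infinite-dimensional torus.
\end{abstract}

\section{Introduction}

Let $(X,d)$ be a compact metric space whose isometry group $G$ acts
transitively, let $\mu$ be its invariant probability measure, and let
$1\le q<\infty$. Give $X^n$ the metric $(\sum_i d(x_i,y_i)^q)^{1/q}$ and put
$$M_nf(x)=\sup_{r>0}\frac1{\mu^n(B(x,r))}\int_{B(x,r)}|f|\,d\mu^n .$$
We denote by $W_n(X,q)$ the least constant $W$ for which
$$\alpha\,\mu^n\{M_nf>\alpha\}\le W\|f\|_1
\qquad(f\in L^1(\mu^n),\ \alpha>0).$$
When $X=\T=\R/\Z$ and $q=2$, the sets $B(x,r)$ are the geodesic balls of
the standard flat torus. Our subject is the following question.

\medskip
\noindent{\bf Problem I.} {\em Is $\sup_nW_n(\T,2)$ finite?}
\medskip

This is the periodic form of a question of Stein and Str\"omberg \cite{SS}.
For Euclidean balls in $\R^n$ they proved the bound $O(n)$ and asked whether
it can be replaced by a constant. Spector and Stockdale \cite{SpSt} recently
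obtained $O(\sqrt n\log n)$. For cubes the constants are unbounded, by a
theorem of Aldaz \cite{Al}. Rates were given by Aubrun \cite{Au} and by
Iakovlev and Str\"omberg \cite{IS}, who reached $n^{1/4}$. For Euclidean
balls, unbounded constants were found for certain measures which are not
translation invariant \cite{Al2}. On $\T^n$ the measure of a ball does not
depend on its center and $r^{-n}\mu^n(B(x,r))$ is nonincreasing, so the
theorem of Naor and Tao \cite{NT} gives $W_n(\T,2)=O(n\log n)$.

Powers of other spaces have been studied mainly for graphs. Spherical means
on powers of complete graphs have dimension-free $L^p$ bounds for $p>1$
\cite{HKS,Kr,GKK}, while for some inhomogeneous graphs they do not
\cite{Gr}. On the hypercube the weak type constant of the spherical means is
at least $c\sqrt n$ \cite{Kr}, but that example says nothing about the
smaller maximal function over balls. We therefore also consider

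\medskip
\noindent{\bf Problem II.} {\em What must $X$ and $q$ satisfy if
$\sup_nW_n(X,q)$ is finite?}
\medskip

Recall that $d^q$ is of \emph{negative type} if
$\sum_{i,j}c_ic_jd(x_i,x_j)^q\le0$ for all finite families of points $x_i$
and real numbers $c_i$ with $\sum c_i=0$. Our main result says that this
classical condition is necessary, and that without it the growth is
polynomial.

\begin{theorem}\label{th1}
Suppose that $d^q$ is not of negative type. Then for every $\eps>0$ there is
$c>0$ such that
$$W_n(X,q)\ge c\,n^{1/6-\eps}\qquad(n\ge1).$$
\end{theorem}

The first consequence contains the negative answer to Problem I.

\begin{theorem}\label{th2}
The lower bound of Theorem \ref{th1} holds in each of the following cases.
\begin{enumerate}
\item $X=\T$ and $1<q<\infty$.
\item $X$ is a compact connected homogeneous Riemannian manifold of positive
dimension and $q=2$, so that $X^n$ is the Riemannian product.
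\item $X$ is a cycle graph with at least four vertices and $q=2$.
\item $X$ is the graph $K_{3,3}$ and $q=1$, so that $X^n$ is its Cartesian
power with the graph metric.
\end{enumerate}
\end{theorem}

The second consequence concerns infinite products. Differentiation of
integrals on $\T^\N$ with respect to bases of rectangles was studied in
\cite{FR} and \cite{Ko}. Here we use centered balls. For positive numbers
$a_i$ with $\sum a_i<\infty$, give $X^\N$ the measure $\mu^\N$ and the metric
$$\rho(x,y)=\Big(\sum_ia_i\,d(x_i,y_i)^q\Big)^{1/q}.$$

\begin{theorem}\label{th3}
Suppose that $d^q$ is not of negative type and that
\begin{equation}\label{cluster}
\sup_{t>0}\#\{i:t\le a_i\le2t\}=\infty .
\end{equation}
For every $0\le\gamma<1/6$ there is $F\ge0$ with
$\int F\log^\gamma(e+F)\,d\mu^\N<\infty$ such that
$$\limsup_{r\to0}\frac1{\mu^\N(B(x,r))}\int_{B(x,r)}F\,d\mu^\N=\infty
\quad\text{for a.e. }x.$$
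\end{theorem}

This applies, for instance, to $\T^\N$ with $q=2$ and $a_i=i^{-2}$.

We do not know whether $1/6$ is the right exponent, and we do not decide the
original question in $\R^n$. Section \ref{sec4} measures how close we come
to it. The counterexample on $\T^n$ needs only radii up to
$C\sqrt{n/\log n}$, while for radii up to $c\sqrt{n/\log n}$ the periodic and
the Euclidean constants agree within a factor $2$.

Two known ideas enter the proof. One is Schoenberg's link \cite{Sch} between
negative type and positivity of the kernels $e^{-\beta d^q}$; see
\cite{FLH,DMO} for its consequences on manifolds. The other is the analysis
of a planted partition in a sparse random graph by second moments and cycle
counts, as in Mossel, Neeman and Sly \cite{MNS}. We use the first to keep
such a model just below its detection threshold while $\beta$ runs through an
interval. Long cycles then distinguish values of $\beta$ which are very close
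to each other.

\section{Proof of Theorem \ref{th1}}\label{sec2}

Throughout this section $d^q$ is not of negative type, and all functions are
real. For $\beta\ge0$ put
$$Z(\beta)=\int e^{-\beta d(x,y)^q}d\mu(y),\qquad
k_\beta(x,y)=\frac{e^{-\beta d(x,y)^q}}{Z(\beta)} .$$
By homogeneity $Z$ does not depend on $x$. On each power $X^n$ we write
$K_\beta$ for the operator with kernel $\prod_ik_\beta(x_i,y_i)$. It is
symmetric, preserves constants and integrals, and is real analytic in
$\beta$. For $\beta>0$ the formula
$e^{-\beta s}=\int_s^\infty\beta e^{-\beta u}du$ exhibits $K_\beta$ as a
probability mixture of ball averages. Hence
\begin{equation}\label{dom}
K_\beta f\le M_nf\qquad(f\ge0).
\end{equation}

\subsection{Flat systems}\label{secflat}

We first look for a function $g$ such that $K_\beta g$ moves with nonzero
speed while its norm hardly changes.

\begin{definition}
Let $\nu\ge3$ be an integer and let $\Gamma\ge1$. A
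\emph{$(\nu,\Gamma)$-flat system} consists of a number $\beta_*>0$ and a
continuous function $g:X^w\to[-1,1]$ of mean zero, where $w\le\Gamma$, with
the following properties. Writing $g_\beta=K_\beta g$, the number
$v=\|g_{\beta_*}\|_2^2$ is positive, and for
$\beta,\beta'\in[\beta_*,\beta_*+1/\Gamma]$,
\begin{gather}
\big|v^{-1}\|g_\beta\|_2^2-1\big|\le\Gamma|\beta-\beta_*|^{\nu+1},
\label{flat}\\
\Gamma^{-1}|\beta-\beta'|^2\le v^{-1}\|g_\beta-g_{\beta'}\|_2^2
\le\Gamma|\beta-\beta'|^2 .\label{speed}
\end{gather}
We call $v$ the \emph{strength} of the system.
\end{definition}

The hypothesis on $d^q$ is used only in the next lemma.

\begin{lemma}\label{two}
There are continuous functions $g_1,g_2$ of mean zero on $X$ and a number
$\beta_*>0$ such that the functions
$\phi_i(\beta)=\log\|K_\beta g_i\|_2^2$ are finite near $\beta_*$, and at
$\beta_*$
\begin{equation}\label{signs}
\phi_1'<0<\phi_2',\qquad \phi_2'\phi_1''-\phi_1'\phi_2''<0 .
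\end{equation}
\end{lemma}

\begin{proof}
The measure $\mu$ has full support, so $k_\beta$ is an approximate identity
as $\beta\to\infty$. Take $x_i,c_i$ violating the negative type inequality.
For large $\beta$ the function $h=\sum c_ik_\beta(\cdot,x_i)$ has mean zero
and satisfies
\begin{equation}\label{posform}
\iint d(x,y)^qh(x)h(y)\,d\mu(x)\,d\mu(y)>0 .
\end{equation}
By the Peter--Weyl theorem, the functions of mean zero in $L^2(\mu)$ form the
Hilbert sum of their $G$-isotypic components. These components have finite
dimension, consist of continuous functions, and are preserved by every
$K_\beta$. After an approximation we may assume that $h$ satisfies
\eqref{posform} and lies in a finite sum $V$ of components.

Expanding the exponential and using \eqref{posform}, we get
$\langle K_\beta h,h\rangle<0$ for small $\beta>0$. On the other hand
$K_\beta|_V$ tends to the identity as $\beta\to\infty$. The least eigenvalue
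of $K_\beta|_V$ therefore vanishes at some $\beta_0>0$. Choose $0\ne g_1\in V$
with $K_{\beta_0}g_1=0$. The analytic function $\|K_\beta g_1\|_2^2$ is not
identically zero, so it has a zero of some finite order $j\ge1$ at $\beta_0$.
As $s\downarrow0$,
\begin{equation}\label{pole}
\phi_1'(\beta_0-s)=-j/s+O(1),\qquad \phi_1''(\beta_0-s)=-j/s^2+O(1).
\end{equation}

The squared Hilbert--Schmidt norm of $K_\beta$ on $L^2(\mu)$ equals
$Z(2\beta)/Z(\beta)^2$. Its derivative at $\beta_0$ is positive, because
$(\log Z)''$ is the variance of a nonconstant function. This derivative is
also the sum of the numbers $\frac d{d\beta}\|K_\beta u\|_2^2$ at $\beta_0$,
where $u$ runs through an orthonormal basis. Take a basis of continuous
functions which contains the constant $1$. One of its other members, which
we call $g_2$, gives a positive term. In particular $K_{\beta_0}g_2\ne0$, so
$\phi_2$ is analytic near $\beta_0$ and $\phi_2'(\beta_0)>0$. By
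\eqref{pole}, condition \eqref{signs} holds at $\beta_*=\beta_0-s$ when $s$
is small.
\end{proof}

\begin{lemma}\label{flatlemma}
For every $\nu\ge3$ there is a $(\nu,\Gamma)$-flat system for some $\Gamma$.
\end{lemma}

\begin{proof}
With the notation of Lemma \ref{two}, the numbers
$$a_0=\phi_2'(\beta_*),\quad b_0=-\phi_1'(\beta_*),\quad
\kappa=-a_0\phi_1''(\beta_*)-b_0\phi_2''(\beta_*)$$
are positive. For positive integers $a,b$ put
$$u_{a,b}(\beta)=\exp\big(a(\phi_1(\beta)-\phi_1(\beta_*))
+b(\phi_2(\beta)-\phi_2(\beta_*))\big).$$
Fix $s\in\R$, take $a=\lfloor Sa_0\rfloor$ and
$b=\lfloor Sb_0+s\sqrt S/a_0\rfloor$, and let $S\to\infty$. At $t=0$ the
first two derivatives of $\log u_{a,b}(\beta_*+t/\sqrt S)$ tend to $s$ and
$-\kappa$, and the higher ones tend to $0$. So each derivative of
$u_{a,b}(\beta_*+t/\sqrt S)$ at $0$ tends to the corresponding derivative of
$$U_s(t)=\exp(st-\kappa t^2/2).$$

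Let $J_s=(U_s'(0),\dots,U_s^{(\nu)}(0))\in\R^\nu$. Its $j$th coordinate is a
polynomial of degree exactly $j$ in $s$. If $s$ is Gaussian with mean $0$ and
variance $\kappa$, then $\E U_s(t)=1$ for all $t$, whence $\E J_s=0$. Every
nonzero linear functional thus takes both signs on $\{J_s:s\ne0\}$. It
follows that $0$ is an interior point of the convex hull of finitely many
$J_s$ with $s\ne0$. This property survives small perturbations of the
vectors. Taking $S$ large, we obtain finitely many pairs $(a_l,b_l)$ such
that the functions $u_l=u_{a_l,b_l}$ satisfy
\begin{equation}\label{hull}
u_l'(\beta_*)\ne0\ \text{ for all }l,\qquad
0\in\operatorname{int}\operatorname{conv}
\big\{(u_l'(\beta_*),\dots,u_l^{(\nu)}(\beta_*))\big\}_l .
\end{equation}
Choose $\theta_l\ge0$ with $\sum\theta_l=1$ so that the derivatives of
$\sum\theta_lu_l$ of orders $1,\dots,\nu$ vanish at $\beta_*$.

Let $h_l=g_1^{\otimes a_l}\otimes g_2^{\otimes b_l}$, with disjoint sets of
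coordinates used for different $l$, and define
\begin{equation}\label{defg}
v=\Big(\sum_l\frac{\|h_l\|_\infty}{\|K_{\beta_*}h_l\|_2}\Big)^{-2},\qquad
g=\sum_l\frac{\sqrt{v\theta_l}}{\|K_{\beta_*}h_l\|_2}\,h_l .
\end{equation}
Then $|g|\le1$ and $g$ has mean zero. Functions of mean zero in disjoint sets
of coordinates are orthogonal. Hence
$\|g_\beta\|_2^2=v\sum\theta_lu_l(\beta)$, which gives \eqref{flat}. For the
same reason, and by the triangle inequality,
\begin{equation}\label{sp2}
v^{-1}\|g_\beta-g_{\beta'}\|_2^2\ge
\sum_l\theta_l\big(\sqrt{u_l(\beta)}-\sqrt{u_l(\beta')}\big)^2 .
\end{equation}
Since $u_l'(\beta_*)\ne0$, this gives the lower bound in \eqref{speed} for
large $\Gamma$. The upper bound holds because $g_\beta$ is smooth in $\beta$.
\end{proof}

\subsection{Critical systems}\label{seccrit}

Fix a $(\nu,\Gamma)$-flat system of strength $v$. In this subsection and the
next, the constants and the meaning of ``large'' do not depend on $\beta_*$,
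$g$ or $v$. This will matter in Section \ref{sec4}.

Let $L$ be a large integer with $L^3v\ge1$, and put
$$m=L^3,\qquad D=(1-2/L)/v,\qquad I=[\beta_*,\beta_*+L^{-1/\nu}],$$
$$\lambda(\beta,\beta')=D\langle g_\beta,g_{\beta'}\rangle .$$
By \eqref{flat}, \eqref{speed} and polarization, for $\beta,\beta'\in I$,
\begin{equation}\label{lam}
1-\frac3L\le\lambda(\beta,\beta)\le1-\frac1L,\qquad
0\le\lambda(\beta,\beta')\le1-\frac{|\beta-\beta'|^2}{4\Gamma}.
\end{equation}

To each edge $e$ of the complete graph on $\{1,\dots,m\}$ attach a point
$x_e\in X^w$ with law $\mu^w$ and a mark $\eta_e\in\{-1,0,1\}$. The mark takes
each of the values $\pm1$ with probability $D/(2m)$. All these variables are
independent. We call the resulting probability space $\Omega$ and write $\E$
for its expectation. For $\sigma\in\{-1,1\}^m$ and $e=\{i,j\}$ let
$\sigma_e=\sigma_i\sigma_j$. Define
\begin{align*}
f_0&=2^{-m}\sum_\sigma\prod_e\big(1+\sigma_e\eta_eg(x_e)\big),\\
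p_\beta&=2^{-m}\sum_\sigma\prod_e\big(1+\sigma_e\eta_eg_\beta(x_e)\big).
\end{align*}
For fixed marks, both functions are probability densities in the variables
$x_e$, they involve only those $x_e$ with $\eta_e\ne0$, and
$p_\beta=K_\beta f_0$.

\begin{lemma}\label{crit}
There are $A=A(\Gamma)$ and an absolute constant $0<\vartheta<1$ such that,
for large $L$ and $\beta,\beta'\in I$,
\begin{gather}
\E p_\beta^2\le\sqrt L,\label{chi}\\
\E\sqrt{p_\beta p_{\beta'}}\le\vartheta
\quad\text{if }|\beta-\beta'|\ge A/\sqrt L .\label{aff}
\end{gather}
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(\beta,\beta)$. Integrating edge by edge, and using
that the product of two independent uniform sign vectors is uniform, we get
$$\E p_\beta^2=2^{-m}\sum_\sigma\prod_e\Big(1+\frac{\lambda\sigma_e}m\Big)
\le2^{-m}\sum_\sigma\exp\Big(\frac\lambda{2m}\Big(\sum_i\sigma_i\Big)^2\Big).$$
If $\xi$ is a standard Gaussian variable, the right side is the mean of
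$\cosh^m(\xi\sqrt{\lambda/m})$. This is at most the mean of
$e^{\lambda\xi^2/2}$, which is $(1-\lambda)^{-1/2}$. Now \eqref{chi} follows
from \eqref{lam}.

For \eqref{aff}, let $\mathcal C$ be the family of simple cycles of the
complete graph with length in $(L,2L]$, regarded as sets of edges. There are
$(m)_\ell/(2\ell)$ cycles of length $\ell$, where
$(m)_\ell=m(m-1)\cdots(m-\ell+1)$. In particular
\begin{equation}\label{first}
\sum_{C\in\mathcal C}m^{-|C|}\le\frac12 .
\end{equation}
We test the two densities against
$$Y=\sum_{C\in\mathcal C}\ \prod_{e\in C}\eta_eg_\beta(x_e).$$
Let $\tau\in\{\beta,\beta'\}$ and fix $\sigma$. Under the density
$\prod_e(1+\sigma_e\eta_eg_\tau(x_e))$ the variables $\eta_eg_\beta(x_e)$ are
independent. Their means are $\sigma_e\lambda(\beta,\tau)/m$, and their second
moments are $\lambda/m$ because the marks are symmetric. The product of the
$\sigma_e$ along a cycle is $1$. Therefore
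\begin{gather}
\E(Yp_\tau)=\sum_{L<\ell\le2L}\frac{(m)_\ell}{2\ell\,m^\ell}\,
\lambda(\beta,\tau)^\ell,\label{mean}\\
\E(Y^2p_\tau)\le\sum_{C,C'\in\mathcal C}m^{-|C\cup C'|}.\label{second}
\end{gather}
In \eqref{mean} we have $1-2/L\le(m)_\ell/m^\ell\le1$. By \eqref{lam}, for
large $L$,
$$\E(Yp_\beta)\ge e^{-6}/5,\qquad
\E(Yp_{\beta'})\le\tfrac12e^{-A^2/(4\Gamma)} .$$
Choose $A$ so that the second bound is at most $e^{-6}/10$.

Next we estimate \eqref{second}. Fix $C$ and sum $m^{-|C'\setminus C|}$ over
$C'$. The cycle $C'=C$ contributes $1$. By \eqref{first}, the cycles having no
edge in common with $C$ contribute at most $1/2$. For every other $C'$ the
edges of $C\cap C'$ form $j\ge1$ vertex-disjoint paths. Such a $C'$ is
determined by the following data.
\begin{itemize}
\item The $j$ common paths. They are given by their $2j$ endpoints on $C$ and
one binary choice, so there are at most $2\binom{2L}{2j}$ possibilities.
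\item The order and the directions in which $C'$ traverses them. There are at
most $2^jj!$ possibilities.
\item The lengths $\ell_1,\dots,\ell_j\ge1$ of the paths of $C'\setminus C$
joining them. As $\sum\ell_i\le2L$, there are at most $\binom{2L}j$
possibilities.
\item The interior vertices of the joining paths. There are at most
$m^{\sum\ell_i-j}=m^{|C'\setminus C|-j}$ possibilities.
\end{itemize}
Since $m=L^3$, the cycles with a given $j$ contribute at most
$$2\binom{2L}{2j}\,2^jj!\binom{2L}jm^{-j}\le\frac{2\cdot16^j}{(2j)!}.$$
The whole sum over $C'$ is at most $\frac32+2(\cosh4-1)<56$. By
\eqref{first}, $\E(Y^2p_\tau)\le28$.

Finally, the Cauchy--Schwarz inequality gives
\begin{align*}
(e^{-6}/10)^2&\le\big(\E\,Y(p_\beta-p_{\beta'})\big)^2\\
&\le\E\big(Y^2(\sqrt{p_\beta}+\sqrt{p_{\beta'}})^2\big)\cdot
\E(\sqrt{p_\beta}-\sqrt{p_{\beta'}})^2
\le224\big(1-\E\sqrt{p_\beta p_{\beta'}}\big),
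\end{align*}
which is \eqref{aff}.
\end{proof}

\subsection{Blocks of independent copies}\label{secblock}

A logarithmic number of independent copies makes the densities nearly
disjoint, and it leaves only polylogarithmically many dyadic levels for their
values.

\begin{lemma}\label{block}
Let $0<\eps<1/6$, $\nu\ge1/\eps$ and $n\ge n_0(\eps,\nu,\Gamma)$. Suppose
that $(\beta_*,g)$ is a $(\nu,\Gamma)$-flat system of strength
$v\ge n^{-\eps}$. Then there are $\alpha\ge1/8$ and a continuous function $f$
on $X^n$ with $0\le f\le2^n$ and $\int f\,d\mu^n=1$ such that
\begin{equation}\label{goal}
\alpha\,\mu^n\Big\{\sup_{\beta_*\le\beta\le\beta_*+1}K_\beta f>\alpha\Big\}
\ge n^{1/6-\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Take $L=\lfloor n^{1/3-\eps}\rfloor$. Then $L^3v\ge1$ for large $n$, so Lemma
\ref{crit} applies. The interval $I$ contains
$N=\lfloor L^{1/2-1/\nu}/A\rfloor$ points $\beta_1,\dots,\beta_N$ at mutual
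distances at least $A/\sqrt L$. Let $Q$ be the least integer with
$\vartheta^Q\le1/(8N)$. Thus $Q=O(\log L)$. On $\Omega^Q$ put
$$P_i=p_{\beta_i}^{\otimes Q},\qquad P^*=\max_iP_i,\qquad H=8L^{Q/2},$$
and let $T$ be the total number of nonzero marks.

Under the probability measure with density $P_i$, each of the four events
$$\{P_i\le1/8\},\quad\{P_i>H\},\quad
\{P_j\ge P_i\text{ for some }j\ne i\},\quad\{T>4QDm\}$$
has probability at most $1/8$. For the first this is clear. For the second we
use $\E P_i^2\le L^{Q/2}$, which follows from \eqref{chi}. For the third we
use \eqref{aff} in the form
$$\E\big(P_i\mathbf 1_{\{P_j\ge P_i\}}\big)\le\E\sqrt{P_iP_j}
\le\vartheta^Q .$$
For the fourth, the density $P_i$ does not change the law of the marks, and
$\E T\le QDm/2$.

Let $E_i$ be the set where none of the four events occurs. These sets are
disjoint, $P^*=P_i$ on $E_i$, and $\E(P_i\mathbf 1_{E_i})\ge1/2$. Adding,
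$$\E\big(P^*\,\mathbf 1_{\{1/8<P^*\le H\}}\mathbf 1_{\{T\le4QDm\}}\big)
\ge N/2 .$$
We can therefore fix the marks so that $T\le4QDm$ and the integral of
$P^*\mathbf 1_{\{1/8<P^*\le H\}}$ in the remaining variables is at least
$N/2$. With these marks, $f=f_0^{\otimes Q}$ depends on at most
$$wT\le4\Gamma QL^3/v=O(n^{1-2\eps}\log n)$$
coordinates in $X$. For large $n$ we may regard it as a function on $X^n$. It
has integral $1$, it satisfies $0\le f\le2^T\le2^n$, and $K_{\beta_i}f=P_i$.

The interval $(1/8,H]$ is covered by $O(\log^2L)$ intervals
$(\alpha,2\alpha]$ with $\alpha\ge1/8$. For one of them
$$\alpha\,\mu^n\{P^*>\alpha\}\ge cN/\log^2L .$$
Since $(\frac13-\eps)(\frac12-\frac1\nu)\ge\frac16-\frac56\eps$, this implies
\eqref{goal} for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
We may assume $\eps<1/6$. Fix $\nu\ge1/\eps$ and a flat system from Lemma
\ref{flatlemma}. Its strength is at least $n^{-\eps}$ for large $n$. By Lemma
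\ref{block} and \eqref{dom}, $W_n(X,q)\ge n^{1/6-\eps}$ for all large $n$. The
remaining $n$ are covered by the trivial bound $W_n(X,q)\ge1$.
\end{proof}

\section{Proofs of Theorems \ref{th2} and \ref{th3}}\label{sec3}

\subsection{Proof of Theorem \ref{th2}}

\begin{proof}
We check in each case that $d^q$ is not of negative type.

On $\T$, give the points $0,\frac14,\frac12,\frac34$ alternating signs. The
quadratic form equals $4\cdot2^{-q}-8\cdot4^{-q}$, which is positive for
$q>1$. On $K_{3,3}$, give the two sides opposite signs. The form equals
$24-18$.

In cases 2 and 3 every point of $X$ is a metric midpoint of two distinct
points. If $d^2$ were of negative type, then $X$ would embed isometrically in
a Hilbert space, by Schoenberg's theorem \cite{Sch}. A point of the image
with largest norm could not be such a midpoint, by the parallelogram law.
\end{proof}

\subsection{Proof of Theorem \ref{th3}}

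\begin{proof}
Write $\bar\mu=\mu^\N$, and let $M$ be the centered maximal operator of
$\rho$. Choose $\eps>0$ with $\gamma<1/6-\eps$, and fix a flat system with
$\nu\ge1/\eps$. For large $k$ let $n=2^k$, and let $f_k,\alpha_k$ be given by
Lemma \ref{block}. Put
$$\delta=\big(n(\beta_*+1)(\operatorname{diam}X)^q\big)^{-1}.$$
By \eqref{cluster} and the pigeonhole principle, there are $t>0$ and $n$
indices $i$ with $t\le a_i\le(1+\delta)t$. Regard $f_k$ as a function of these
coordinates of $X^\N$. For these indices and $0<\beta\le\beta_*+1$ we have
$k_{\beta a_i/t}\ge e^{-1/n}k_\beta$, since $Z$ is decreasing. The normalized
kernel $\exp(-\beta\rho^q/t)$ is a mixture of ball averages, and it is the
product over all $i$ of the kernels $k_{\beta a_i/t}$. Hence
$Mf_k\ge e^{-1}K_\beta f_k$. By \eqref{goal} there is an open set $E_k$ with
$$Mf_k>\alpha_k/e\ \text{ on }E_k,\qquad
\alpha_k\bar\mu(E_k)\ge n^{1/6-\eps}.$$

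We now use random translations, as in Stein \cite{St}. Let
$N_k=\lceil1/\bar\mu(E_k)\rceil$, and choose isometries $T_{k,j}\in G^\N$,
$j\le N_k$, independently according to Haar measure. Put
$$F_k=\frac{ek}{\alpha_k}\sum_{j\le N_k}f_k\circ T_{k,j},\qquad
F=\sup_kF_k .$$
Then $\int F_k\,d\bar\mu\le2ek\,n^{\eps-1/6}$ and
$F_k\le2^n\int F_k\,d\bar\mu$. Consequently
$$\int F\log^\gamma(e+F)\,d\bar\mu\le
\sum_k\int F_k\log^\gamma(e+F_k)\,d\bar\mu
\le C\sum_kk\,2^{k(\gamma+\eps-1/6)}<\infty .$$
For fixed $x$ the events $\{T_{k,j}x\in E_k\}$ are independent, and the sum of
their probabilities diverges. Each of them implies $MF(x)>k$. By the
Borel--Cantelli lemma and Fubini's theorem, the isometries can be chosen so
that $MF=\infty$ almost everywhere. Averages of $F$ over balls of radius at
least $r_0$ are bounded by $\|F\|_1/\bar\mu(B(x,r_0))<\infty$. So the averages
are unbounded as $r\to0$.
\end{proof}

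\section{The torus and the Euclidean problem}\label{sec4}

In this section $X=\T$ and $q=2$. Let $M_{n,R}$ be the maximal operator over
the balls of $\T^n$ with radius at most $R$, and let $W_{n,R}$ be its weak
type constant. Let $w_n$ be the weak type constant of the centered maximal
operator over Euclidean balls in $\R^n$.

\begin{theorem}\label{th4}
\begin{enumerate}
\item If $0<R^2\le n/(8\log4n)$, then $w_n\le W_{n,R}\le2w_n$.
\item For every $\eps>0$ there are $c,C>0$ such that
$W_{n,R}\ge c\,n^{1/6-\eps}$ whenever $n\ge2$ and $R^2\ge Cn/\log n$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. The lower bound follows by shrinking a compactly supported function on
$\R^n$, together with a bounded range of radii, into a small part of the
torus. For the upper bound, identify the ball of $\T^n$ with
$B_r\cap[-\frac12,\frac12]^n$, where $B_r$ is the Euclidean ball. When
$r>1/2$, the cap $B_r\cap\{x_1>\frac12\}$ lies in a ball of radius
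$(r^2-\frac14)^{1/2}$. So the proportion of $B_r$ outside the cube is at most
$2ne^{-n/(8r^2)}\le\frac12$. Thus $M_{n,R}f$ is at most twice the Euclidean
maximal function, over radii at most $R$, of the periodic extension of $f$.
Apply the Euclidean inequality to this extension restricted to a large cube,
and let the cube grow.

2. We may assume that $\eps<1/6$ and that $n$ is large. Fix $\nu\ge1/\eps$.
We need flat systems with large $\beta_*$. The function $\cos2\pi jx$ is an
eigenfunction of $K_\beta$ with eigenvalue $I_j(\beta)/I_0(\beta)$, where
\begin{align*}
I_j(\beta)&=\int_{-1/2}^{1/2}e^{-\beta x^2}\cos2\pi jx\,dx\\
&=\sqrt{\pi/\beta}\;e^{-\pi^2j^2/\beta}
-2(-1)^je^{-\beta/4}\int_0^\infty e^{-\beta u-\beta u^2}\cos2\pi ju\,du .
\end{align*}
Let $k\to\infty$ through the even integers, and let $\beta=2\pi k+y$ with
complex $y=O(\log k)$. For $j=k$ the last integral is $(1+o(1))/(4\pi k)$, by
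the substitution $s=2\pi ku$. Hence
$$e^{\pi k/2}I_k(\beta)=\frac{1+o(1)}{\sqrt{2k}}\,e^{y/4}
-\frac{1+o(1)}{2\pi k}\,e^{-y/4}.$$
For $j=k/2$ and $j=0$ the first term of $I_j$ dominates. Put
$b_k=2\pi k-\log(2\pi^2k)$. Locally uniformly for complex $t$,
$$\frac{I_k(b_k+t)}{I_0(b_k+t)}=c_k\big(\sinh(t/4)+o(1)\big),\qquad
\frac{I_{k/2}(b_k+t)}{I_0(b_k+t)}=c_k'\big(e^{t/16}+o(1)\big),$$
with numbers $c_k,c_k'\ge e^{-O(k)}$.

Take $g_1=\cos2\pi kx$, $g_2=\cos\pi kx$ and $\beta_*=b_k-1$. Up to additive
constants, $\phi_1(b_k+t)$ and $\phi_2(b_k+t)$ converge near $t=-1$, with all
their derivatives, to $2\log|\sinh(t/4)|$ and $t/8$. These limits satisfy
\eqref{signs} at $t=-1$. Apply the proof of Lemma \ref{flatlemma} to the
limits to choose the pairs $(a_l,b_l)$. Condition \eqref{hull} is open, so
the same pairs satisfy it for all large even $k$. Choose the weights
$\theta_l$ for each $k$, and define $g$ by \eqref{defg}. On a fixed interval
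around $\beta_*$ the derivatives of the $u_l$ up to order $\nu+1$ are bounded
uniformly in $k$, and $u_l$ and $|u_l'|$ are bounded below. Moreover
\eqref{sp2} is now an equality, since the $h_l$ are eigenfunctions whose
eigenvalues do not vanish on that interval. We thus have
$(\nu,\Gamma)$-flat systems with
$$\beta_*\ge k,\qquad v\ge e^{-C_0k},$$
where $\Gamma$ and $C_0$ do not depend on $k$.

Let $k$ be the largest even integer not exceeding $(\eps/C_0)\log n$. Then
$v\ge n^{-\eps}$, and Lemma \ref{block} supplies $f$ and $\alpha$. Choose $C$
so that $R^2\ge Cn/\log n$ implies $\beta_*R^2\ge4n$. For $\beta\ge\beta_*$
and any distance $s$,
$$e^{-\beta s^2}\le\big(e^{-\beta s^2}-e^{-\beta R^2}\big)_+
+e^{-2n}e^{-\beta s^2/2}.$$
After division by $Z(\beta)^n$, the first term on the right is a mixture of
ball averages with radii at most $R$ and total weight at most $1$. A change of
variable gives $Z(\beta/2)\le\sqrt2\,Z(\beta)$. Since $f\le2^n$,
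$$K_\beta f\le M_{n,R}f+e^{-2n}2^{3n/2}.$$
The last term is less than $1/16\le\alpha/2$ for large $n$. By \eqref{goal},
$W_{n,R}\ge\frac12n^{1/6-\eps}$.
\end{proof}

\end{document}
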